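\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\cH}{\mathcal H}
\newcommand{\ep}{\varepsilon}
\title[Length scales of non-scattering wave maps]{The length scales of global, non-scattering solutions to the energy critical wave maps equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We study which functions $\lambda(t)$ occur as the soliton length scale of a global 1-equivariant wave map from $\mathbb R^{1+2}$ to $\mathbb S^2$. Every such scale satisfies $\int^\infty\lambda^2t^{-3}dt<\infty$. Conversely, $\lambda$ occurs if this integral and a weighted integral of $\lambda''$ are finite. In particular, $t^\nu$ occurs exactly when $\nu<1$, $t/\log^bt$ occurs exactly when $b>\frac12$, and infinite time blow-up can be arbitrarily fast. For a class containing all scales with $|\lambda'|\le C\lambda/t$, we obtain a necessary and sufficient condition. The same results hold for finite time blow-up. The solutions are constructed by prescribing $\partial_ru$ at $r=0$ and solving the equation in the direction of increasing $r$.
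\end{abstract}
\maketitle

\section{Introduction}
A 1-equivariant map $(\sin u\cos\vartheta,\sin u\sin\vartheta,\cos u)$ from $\mathbb R^{1+2}$ to $\mathbb S^2$, with $u=u(t,r)$ and polar coordinates $(r,\vartheta)$, is a wave map when
\begin{equation}\label{wm}
-u_{tt}+u_{rr}+\frac1ru_r-\frac{\sin 2u}{2r^2}=0 .
\end{equation}
This equation conserves $E=\int_0^\infty(u_t^2+u_r^2+r^{-2}\sin^2u)\,r\,dr$. Its soliton of length scale $\lambda$ is $Q_\lambda(r)=2\arctan(r/\lambda)$. By a \emph{free wave} we mean a solution of
\begin{equation}\label{lin}
-v_{tt}+v_{rr}+\frac1rv_r-\frac v{r^2}=0
\end{equation}
with $(v,v_t)\in\cH=\cH(0,\infty)$, where
\[
\|(f,g)\|_{\cH(a,b)}^2=\int_a^b\Big(g^2+f_r^2+\frac{f^2}{r^2}\Big)r\,dr .
\]
The soliton resolution theorem of Duyckaerts, Kenig, Martel and Merle \cite{DKMM} and Jendrej and Lawrie \cite[Theorem 1]{JL} states the following. For every finite energy solution of \eqref{wm} on $[T,\infty)$, there are integers $m$ and $n\ge0$, signs $\iota_j$, continuous scales $\lambda_1(t)\ll\dots\ll\lambda_n(t)\ll t$, and a free wave $v$ such that
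\begin{equation}\label{res}
\Big\|\Big(u-m\pi-\sum_{j=1}^n\iota_j(Q_{\lambda_j(t)}-\pi)-v,\ u_t-v_t\Big)\Big\|_{\cH}\to0,\qquad t\to\infty .
\end{equation}
It does not say which scales occur. We call a positive continuous function $\lambda(t)=o(t)$ \emph{attainable} if there are a finite energy solution $u$, defined for large $t$, and a free wave $v$ with
\begin{equation}\label{dec}
\|(u-Q_{\lambda(t)}-v,\ u_t-v_t)\|_{\cH}\to0,\qquad t\to\infty .
\end{equation}
We write $\tilde\lambda\sim\lambda$ if $\tilde\lambda/\lambda\to1$. In that case $\lambda$ is attainable if and only if $\tilde\lambda$ is.

Pillai \cite{P1} showed that scales comparable to $\log^{-b}t$, with suitable symbol estimates, are attainable. In \cite{P2} he proved attainability, with error $O(t^{C_u-1}\log t)$ in \eqref{dec}, when
\begin{equation}\label{pillai}
-\frac{C_l}t\le\frac{\lambda'}\lambda\le\frac{C_u}t,\qquad \frac{|\lambda^{(k)}|}\lambda\le\frac{C_k}{t^k}\quad(k\ge2),
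\end{equation}
provided that $C_u<\frac1{30}-\frac{C_l}5$ and that $C_l,C_u,C_2\ge0$ satisfy two further smallness conditions. To our knowledge, this is the largest class known so far. Here we find the whole range of rates, and we decide attainability throughout the class \eqref{pillai} with arbitrary constants.

To state the results, let $\lambda$ be smooth and positive on some $[T_\lambda,\infty)$, let $1<p\le2$, and put
\begin{equation}\label{delta}
L(t)=\log\Big(2+\frac t{\lambda(t)}\Big),\qquad
\delta(T)=\Big(\int_{T/4}^{4T}\Big(\frac{\lambda}{t}+t|\lambda''|L\Big)^p\frac{dt}t\Big)^{1/p}.
\end{equation}
Let $\Lambda_p$ be the set of $\lambda$ with $\int^\infty\delta(T)^2\,dT/T<\infty$. Then $\Lambda_2\subset\Lambda_p$, and $\lambda\in\Lambda_2$ means that
\begin{equation}\label{L2}
\int^\infty\Big(\frac{\lambda(t)^2}{t^3}+t\,\lambda''(t)^2L(t)^2\Big)dt<\infty .
\end{equation}

\begin{theorem}\label{thmA}
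Every $\lambda\in\Lambda_p$, $1<p\le2$, is attainable, by a solution with $u_r(t,0)=2/\lambda(t)$. If also $\lambda\ge t^{-C}$ and $\lambda+t^2|\lambda''|\le Ct^\nu$ for large $t$, with some $C$ and some $0\le\nu<1$, then the norm in \eqref{dec} is $O(t^{\nu-1}\log t)$.
\end{theorem}

\begin{theorem}\label{thmB}
For every finite energy solution on $[T,\infty)$, every scale in \eqref{res} satisfies
\begin{equation}\label{nec}
\int^\infty\frac{\lambda(t)^2}{t^3}\,dt<\infty .
\end{equation}
\end{theorem}

\begin{theorem}\label{thmC}
Let $\lambda$ be positive and continuous, and suppose that
\begin{equation}\label{reg}
\lambda(t')/\lambda(t)\to1\quad\text{whenever }t\to\infty\text{ and }t'/t\to1 .
\end{equation}
Then $\lambda$ is attainable if and only if $\lambda\sim\tilde\lambda$ for some $\tilde\lambda\in\Lambda_2$.
\end{theorem}

Condition \eqref{reg} holds whenever $|\lambda'|\le C\lambda/t$. For finite time blow-up, we place the singularity at $t=0$. We call $\lambda(t)=o(t)$ \emph{attainable at $0$} if some finite energy solution on an interval $(0,T]$ satisfies $\|(u-Q_{\lambda(t)},u_t)\|_{\cH(0,t)}\to0$ as $t\to0^+$.

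\begin{theorem}\label{thmD}
The first assertion of Theorem \ref{thmA}, and Theorems \ref{thmB} and \ref{thmC}, remain true for solutions blowing up at $t=0$, with $t\to0^+$ and $\int_0$ in place of $t\to\infty$ and $\int^\infty$.
\end{theorem}

\noindent\textit{Remark 1.} If \eqref{pillai} holds, then $t^{-C_l}\lesssim\lambda\lesssim t^{C_u}$. Hence Theorem \ref{thmA} with $\nu=C_u$ gives the main theorem of \cite{P2}, including its error estimate, with all the smallness conditions replaced by $C_u<1$.

\smallskip\noindent\textit{Remark 2.} (The range of rates.) Let $\lambda$ be a logarithmico-exponential function in the sense of Hardy \cite{H}. Then $\lambda$ \emph{is attainable if and only if \eqref{nec} holds}. To see this, write $\lambda=t\ell(s)$ with $s=\log t$, so that \eqref{L2} reads
\[
\int^\infty\big(\ell^2+(\ell_s+\ell_{ss})^2\log^2(2+1/\ell)\big)ds<\infty .
\]
Functions in Hardy's class are eventually monotone. So \eqref{nec} gives $\ell\to0$, and if $f\to0$ is in the class, then $f_s\to0$ and $f_s\in L^1\cap L^2$. Applying this successively to $\ell\log\ell-\ell$, $\ell_s\log\ell$ and $\sqrt\ell$ gives \eqref{L2}.

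Thus $t^\nu$ is attainable exactly when $\nu<1$, and $t/\log^bt$ exactly when $b>\frac12$. The scales $e^{-t}$ and $e^{-e^t}$ are attainable. In the same way, $e^{-1/t}$ is attainable at $0$, and $t|\log t|^{-b}$ is attainable at $0$ exactly when $b>\frac12$.

\smallskip\noindent\textit{Remark 3.} (Arbitrarily fast blow-up.) Every positive continuous function on $[1,\infty)$ is eventually larger than some attainable scale. Take $\lambda=\sum c_j\beta(t-j)^4$, where $\beta\in C_c^\infty((-1,1))$ is positive on $[-\frac12,\frac12]$ and $0<c_j\le e^{-2j}$ are as small as we like. Then $|\lambda''|\lesssim e^{-t}\lambda^{1/2}$, so \eqref{L2} holds.

\smallskip\noindent\textit{Remark 4.} (Oscillating scales.) The functions $e^{-t}(2+\sin t)$ and $2+\sin(t^\gamma)$, $0<\gamma<\frac12$, belong to $\Lambda_2$. By Lemma \ref{glue} below, every $\lambda$ satisfying \eqref{reg} and $\lambda\le t/\log^bt$ for some $b>\frac12$ is attainable.

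\smallskip\noindent\textit{Remark 5.} (The second term of \eqref{L2} is needed.) The symbol
\[
\lambda=t\,(\log t)^{-1/2}(\log\log t)^{-1}(2+\sin\log t)
\]
satisfies \eqref{nec} but is not attainable. Indeed, on $[T,e^{2\pi}T]$ any $\tilde\lambda\sim\lambda$ is at distance $\gtrsim\lambda(T)$ from all affine functions. So \eqref{L2} for $\tilde\lambda$ would imply $\int^\infty\ell^2\log^2\ell\,ds<\infty$, which is false.

\smallskip\noindent\textit{Remark 6.} (What remains open.) Theorem \ref{thmC} is false without \eqref{reg}. For $\beta\ge0$ as in Remark 3, the scale $1+\sum_j\beta(2^{-j/4}(t-2^j))$ lies in $\Lambda_p$ for $p<\frac32$, so it is attainable. For any equivalent scale, the $j$th bump contributes $\gtrsim2^{j/4}$ to \eqref{L2}. For scales violating \eqref{reg}, we have Theorems \ref{thmA} and \ref{thmB}, but not a necessary and sufficient condition.

\smallskip
We now mention other related work. The one-soliton decomposition \eqref{dec} was obtained for degree one solutions below three times the soliton energy by C\^ote, Kenig, Lawrie and Schlag \cite{CKLS}. Donninger and Krieger \cite{DK} constructed global solutions with scale $t^\nu$, $|\nu|$ small, for the quintic wave equation in three dimensions.

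Finite time blow-up for \eqref{wm} with scale $t^{1+\nu}$ is due to Krieger, Schlag and Tataru \cite{KST} for $\nu>\frac12$, and to Gao and Krieger \cite{GK} for $\nu>0$. Other rates were found by Rapha\"el and Rodnianski \cite{RR}, Jendrej, Lawrie and Rodriguez \cite{JLR}, and Jeong \cite{Je}. These works give information on regularity, stability or the radiation which we do not obtain. Our solutions are smooth inside a light cone, and elsewhere we only claim finite energy. In higher equivariance classes, solutions with several solitons are constructed in \cite{J,JK,KP,HK}, and restrictions on the radiation are proved in \cite{JYZ}.

\section{Notation}
Implicit constants may depend on $p$, on fixed cutoffs, and on the given scale or solution, but not on the large time $T$. \emph{Rescaling to $T=1$} means replacing $u(t,r)$ by $u(Tt,Tr)$ and $\lambda(t)$ by $\lambda(Tt)/T$. We put $\xi=t-r$ and $\eta=t+r$. If $u$ solves \eqref{wm}, then so does $w=m\pi-u$, and $\psi=\sqrt r\,w$ satisfies
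\begin{equation}\label{psi}
4\psi_{\xi\eta}=r^{-3/2}\Big(\frac w4-\frac{\sin2w}2\Big),\qquad\text{so that}\qquad|\psi_{\xi\eta}|\le\frac{|\psi|}{r^2}.
\end{equation}

We use the following standard facts about finite energy solutions \cite{STZ2}, \cite[Section 2]{JL}. The Cauchy problem is locally well posed, with finite speed of propagation. Singularities form only at $r=0$, and $|w|$ is bounded in terms of $E$ and $w(t,0)$. The fluxes $\int(rw_\eta^2+r^{-1}\sin^2w)\,d\eta$ along $\xi=\text{const}$ and $\int(rw_\xi^2+r^{-1}\sin^2w)\,d\xi$ along $\eta=\text{const}$ are $O(E)$.

On compact time intervals, a finite energy solution is a limit of smooth ones in the energy norm. For $r>0$ the equation is a one-dimensional wave equation with Lipschitz nonlinearity, so the $L^2_{\rm loc}$ traces of first derivatives on lines converge as well. This justifies the integrations by parts in Section \ref{secnec}.

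Finally, every free wave satisfies $\|(v,v_t)\|_{\cH(0,t/2)}+\|v\|_{L^\infty}\to0$; see \cite{CKS}. Together with \eqref{res} and $\|f\|_{L^\infty}\lesssim\|(f,0)\|_\cH$, this gives, for every $\alpha>0$,
\begin{equation}\label{rad}
\|(u-m\pi-v,\ u_t-v_t)\|_{\cH(\alpha t,\infty)}+\sup_{r\ge\alpha t}|u-m\pi|\to0 .
\end{equation}

\section{Summary of the proof}
In \cite{P2}, the radiation is chosen by matching asymptotic expansions, and the remainder is found by a contraction argument backward in time, which needs small constants. We do not choose the radiation in advance. We prescribe $u(t,0)=0$ and $u_r(t,0)=2/\lambda(t)$, and treat $r$ as the evolution variable. In this direction the soliton potential is integrable, so Gronwall's inequality handles it with no smallness assumption and no spectral theory. Exchanging $t$ and $r$ is classical, both for the Euler--Poisson--Darboux equation \cite{Co} and in the control of one-dimensional waves \cite{Z}.

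Section \ref{seccone} shows that $u-Q_{\lambda(t)}$ has size $\delta(t)$ for $r\le t/2$. It then shows that square integrability of $\delta$ implies finite flux through a forward light cone. In Section \ref{secexact} we extend the solution outside this cone by a backward compactness argument, in the spirit of \cite{J}. Section \ref{secdec} gives the decomposition.

In Section \ref{secnec} we evolve in the direction of decreasing $r$. The flux through a cone controls the energy in the region $r\asymp t$ in a square integrable way. This is a quantitative version of the decay proved in \cite{STZ1,CTZ}. A monotonicity formula carries this control down to the soliton and proves Theorem \ref{thmB}. It is written in terms of the Bogomol'nyi variable used in \cite{RS,RR}.

For Theorem \ref{thmC} we test the equation against the scaling resonance, as is done in \cite{JLR,P1}. This bounds $\lambda''\log(t/\lambda)$ in a weak sense, up to quadratic errors. The main work is to gain one logarithm in those errors.

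\section{Construction inside a light cone}\label{seccone}
Fix $\lambda\in\Lambda_p$. Then $\delta(T)\to0$ and $\sum_j\delta(2^j)^2<\infty$.

\subsection{Estimates on $\lambda$}
Put $M=|\lambda''|L+\lambda'^2/\lambda$ and $J=[\frac12,3]$.

\begin{lemma}\label{lam}
Let $T$ be large and $\delta=\delta(T)$. After rescaling to $T=1$,
\[
\sup_J\big(\lambda+|\lambda'|+\lambda'^2L\big)+\|M\|_{L^p(J)}\lesssim\delta .
\]
\end{lemma}
\begin{proof}
We have $\|\lambda\|_{W^{2,p}(1/4,4)}\lesssim\delta$, so $\lambda+|\lambda'|\lesssim\delta$ on $[\frac14,4]$. Let $\chi\ge0$ be a cutoff supported in $(\frac14,4)$ and equal to $1$ on $J$, and let $X=\int(\chi^2\lambda'^2/\lambda)^p$. Integration by parts and H\"older's inequality give
\[
X=\frac1{p-1}\int\big(\chi^{2p}|\lambda'|^{2p-2}\lambda'\big)'\lambda^{1-p}
\lesssim\int\Big(\frac{\chi^2\lambda'^2}\lambda\Big)^{p-1}(|\lambda''|+|\lambda'|)\lesssim X^{1-1/p}\delta .
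\]
This bounds $M$. On $J$ we also have $\lambda'^2L\lesssim M$ and $|(\lambda'^2L)'|\lesssim\delta M+\delta^2$, which bounds $\lambda'^2L$.
\end{proof}

In particular $\lambda=o(t)$ and $\lambda'^2L\to0$.

\subsection{The Cauchy problem with data on the axis}
Write $Q=Q_{\lambda(t)}$ and $u=Q+\ep$. Then \eqref{wm} becomes
\begin{equation}\label{eps}
\ep_{rr}+\frac1r\ep_r-\frac\ep{r^2}-\ep_{tt}=S+N(\ep),
\end{equation}
where
\[
S=Q_{tt}=-\frac{2r\lambda''}{r^2+\lambda^2}+\frac{4r\lambda\lambda'^2}{(r^2+\lambda^2)^2},\qquad
N(\ep)=-\frac2{r^2}\int_0^\ep\sin^2(Q+x)\,dx .
\]
Let $\Delta(t,r)=\{(s,\rho):0<\rho<r-|t-s|\}$. The Riemann function of $\partial_r^2-\partial_t^2-\frac3{4r^2}$ is a Legendre function \cite{Co}. Consequently, the solution of \eqref{eps} with right side $f$ and zero data on the axis is
\[
\mathcal Gf(t,r)=\frac12\iint_{\Delta(t,r)}\Big(\frac\rho r\Big)^{1/2}P_{1/2}(z)f(s,\rho)\,ds\,d\rho,\qquad z=\frac{r^2+\rho^2-(t-s)^2}{2r\rho}.
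\]
Here $1\le z\le r/\rho$. Laplace's formula $P_{1/2}(z)=\frac1\pi\int_0^\pi(z+\sqrt{z^2-1}\cos x)^{1/2}dx$ and Jensen's inequality give $0\le P_{1/2}(z)\le z^{1/2}$. Hence
\begin{equation}\label{G}
|\mathcal Gf(t,r)|\le\frac12\iint_{\Delta(t,r)}|f| .
\end{equation}

\begin{lemma}
Equation \eqref{eps} has a smooth solution on $\{0<r<t-T_\lambda\}$ with $\ep=\mathcal G(S+N(\ep))$. Locally uniformly in $t$, it satisfies $\partial_t^k\partial_r^j\ep=O(r^{3-j})$ as $r\to0$, for $j\le2$ and all $k$.
\end{lemma}
\begin{proof}
Consider the points for which $[t-r,t+r]$ lies in a fixed compact interval. There $S=O(r)$, and $\partial_\ep N$ is bounded when $|\ep|\le r$. By \eqref{G}, for small $r$ the map $\ep\mapsto\mathcal G(S+N(\ep))$ is a contraction on $\{|\ep|\le r\}$ in the norm $\sup|\ep|/r$. Its fixed point is $O(r^3)$.

Since $\mathcal G$ commutes with translations in $t$, the same estimate for difference quotients gives $\partial_t^k\ep=O(r^3)$. Regarding \eqref{eps} as an ODE in $r$ then gives smoothness and the bounds on $r$ derivatives. Away from the axis, \eqref{eps} is a one-dimensional wave equation with a globally Lipschitz nonlinearity. So the solution continues to the whole triangle over the interval. By uniqueness, the solutions for different intervals agree.
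\end{proof}

Thus $u$ solves \eqref{wm} inside a forward cone, $u/r$ has bounded second derivatives near the axis, and $u_r(t,0)=2/\lambda(t)$. Until the end of Section \ref{secdec}, $w=\pi-u$ and $\psi=\sqrt r\,w$.

\subsection{Small $r$ estimates}
\begin{proposition}\label{inner}
For large $T$ and $T\le t\le2T$,
\begin{equation}\label{in1}
\|(\ep,\ep_t)(t)\|_{\cH(0,t/2)}+|w(t,t/2)|\lesssim\delta(T).
\end{equation}
Moreover,
\begin{equation}\label{in2}
\int_T^{2T}\Big(\psi_t^2+\psi_r^2+\frac{\psi^2}{t^2}\Big)(t,t/2)\,dt\lesssim\delta(T)^2 .
\end{equation}
\end{proposition}
\begin{proof}
Rescale to $T=1$. We work on the triangle $D=\{(t,r):[t-r,t+r]\subset J\}$, which contains $\{1\le t\le2,\ r\le t/2\}$. On $D$,
\begin{equation}\label{SN}
\int_0^{5/4}|S|\,dr+r|S|\lesssim M(t),\qquad
|N(\ep)|\le\frac{|\ep|}{r^2}\min\{2,\ 4\sin^2Q+4\ep^2\}.
\end{equation}
Let $\gamma=1-1/p>0$. Assume that $|\ep|\le\delta^{1/2}r^\gamma$ on $D\cap\{r\le R\}$, which is true for small $R$. Then $\int\ep^2dr/r\lesssim\delta$ on each time slice of this set. For $0<\kappa\le\infty$, define
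\[
A_\kappa(t)=\sup\big\{|\ep(t,r)|/r:\ (t,r)\in D,\ r\le R,\ r\le\kappa\lambda(t)\big\},\qquad x(\kappa)=\|A_\kappa\|_{L^p(J)}<\infty .
\]

Let $\kappa\le\delta^{-1/2}$, so that $\kappa|\lambda'|\le1$ on $J$ by Lemma \ref{lam}. If $r\le\kappa\lambda(t)$ and $(s,\rho)\in\Delta(t,r)$, then
\[
\rho\le\kappa\lambda(t)-|t-s|\le\kappa\lambda(s).
\]
Since $\sin Q=2k/(1+k^2)$ at $\rho=k\lambda(s)$, \eqref{G} and \eqref{SN} give
\begin{equation}\label{avg}
|\ep(t,r)|\lesssim\int_{t-r}^{t+r}\Big(M+\delta A_\infty+\int_0^\kappa h(k)A_k\,dk\Big)(s)\,ds,\qquad h(k)=\frac k{(1+k^2)^2}.
\end{equation}
This also holds for $\kappa=\infty$. Dividing by $r$ and applying the Hardy--Littlewood maximal inequality, we get
\[
x(\kappa)\lesssim\delta+\delta x(\infty)+\int_0^\kappa h(k)x(k)\,dk\qquad\text{for }\kappa\le\delta^{-1/2}\text{ and for }\kappa=\infty .
\]
As $h\in L^1$, Gronwall's inequality gives $x(\kappa)\lesssim\delta+\delta x(\infty)$ for $\kappa\le\delta^{-1/2}$. Since $\int_{\delta^{-1/2}}^\infty h\lesssim\delta$, the same bound follows for $\kappa=\infty$. Hence $x(\infty)\lesssim\delta$. Now \eqref{avg} and H\"older's inequality give $|\ep|\lesssim\delta r^\gamma$. This improves the assumption, so by continuity in $R$ both bounds hold on all of $D$.

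Next let $\varphi=\sqrt r\,\ep$ and $B=(M+A_\infty)\mathbf 1_J$, so that $\|B\|_{L^p}\lesssim\delta$. By \eqref{SN},
\[
|\varphi_{rr}-\varphi_{tt}|=\sqrt r\,\big|S+N(\ep)+\tfrac34r^{-2}\ep\big|\lesssim r^{-1/2}B(t).
\]
Integrating along characteristics from the axis,
\[
|(\varphi_r\pm\varphi_t)(t,r)|\lesssim B_\pm(t\pm r),\qquad B_\pm(y)=\int_0^2\rho^{-1/2}B(y\mp\rho)\,d\rho .
\]
Since $p>1$, Young's inequality gives $\|B_\pm\|_{L^2}\lesssim\delta$. So the first derivatives of $\varphi$ are $O(\delta)$ in $L^2$ on time slices and on the line $r=t/2$. It remains to use $|\ep|\lesssim\delta r^\gamma$ and, on that line, $|\pi-Q|+|Q_t|+|Q_r|\lesssim\delta$.
\end{proof}

\subsection{Large $r$ estimates}
The line $r=t/2$ is the line $\eta=3\xi$. Fix a large $\xi_0$ and consider the region $\xi_0\le\xi\le\eta/3$. For $\eta\ge3\xi_0$, let
\[
Z_0(\eta)=\Big(|\psi_\xi|+|\psi_\eta|+\frac{|\psi|}\eta\Big)(\xi,\eta)\Big|_{\xi=\eta/3},\qquad
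Z(\eta)=\sup_{\xi_0\le\xi\le\eta/3}\Big(|\psi_\eta|+\frac{|\psi|}\eta\Big),
\]
and let $\psi_0$ be the value of $\psi$ at $(\xi,\eta)=(\xi_0,3\xi_0)$.

\begin{proposition}\label{outer}
For $0\le\theta\le\frac13$, with norms taken over any interval $(3\xi_0,\eta_1)$ and an absolute constant,
\[
\|\eta^\theta Z\|_{L^2}\lesssim\|\eta^\theta Z_0\|_{L^2}+\xi_0^{\theta-1/2}|\psi_0| .
\]
Also, $|\psi(\xi,\eta)|\le|\psi_0|+\int_{3\xi_0}^\eta(Z_0+Z)$.
\end{proposition}
\begin{proof}
For $K\ge3$, let $a_K(\eta)$ and $n_K(\eta)$ be the suprema of $|\psi_\eta|$ and $|\psi|/\eta$ over $\max(\xi_0,\eta/K)\le\xi\le\eta/3$. In our region $r\ge\eta/3$. Integrating \eqref{psi} in $\xi=\eta/k$ gives
\[
a_K(\eta)\le Z_0(\eta)+C\int_3^Kn_k(\eta)\frac{dk}{k^2}.
\]
Integrating first along $\eta=3\xi$ and then along $\xi=\text{const}$ gives
\[
n_K(\eta)\le\frac1\eta\Big(|\psi_0|+\int_{3\xi_0}^\eta(Z_0+a_K)\Big),
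\]
which implies the second assertion. Let $X$ be the right side of the first assertion. Since $\theta<\frac12$, Hardy's inequality yields
\[
\|\eta^\theta n_K\|_{L^2}+\|\eta^\theta a_K\|_{L^2}\lesssim X+\int_3^K\|\eta^\theta n_k\|_{L^2}\frac{dk}{k^2}.
\]
Gronwall's inequality bounds the left side by $CX$, uniformly in $K$.
\end{proof}

By \eqref{in2}, $Z_0\in L^2(3\xi_0,\infty)$. Hence $Z\in L^2$ and $|\psi|=o(\eta^{1/2})$. Therefore $w\to0$ along the cone $r=t-\xi_0$, and the flux
\begin{equation}\label{flux}
\mathcal F(t)=\int_t^\infty\Big(r(w_t+w_r)^2+\frac{\sin^2w}r\Big)(s,s-\xi_0)\,ds\lesssim\int_t^\infty Z^2\,d\eta
\end{equation}
is finite for $t\ge3\xi_0$.

\section{Constructing the global solution}\label{secexact}
We keep $u$ on the cone $\mathcal C=\{r\le t-\xi_0\}$, and now define it outside.

\begin{proposition}\label{ext}
For some $T_1$, there is a finite energy solution on $[T_1,\infty)$ which equals $u$ on $\mathcal C$ and satisfies
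\begin{equation}\label{exten}
\|(w,w_t)(t)\|_{\cH(t-\xi_0,\infty)}^2\lesssim\mathcal F(t).
\end{equation}
\end{proposition}
\begin{proof}
For a large integer $j$, let $R_j=j-\xi_0$. At time $j$, take the data $(w,w_t)$ for $r\le R_j$ and $(w(j,R_j)R_j/r,\,0)$ for $r>R_j$. Let $w_j$ be the corresponding solution backward in time. By finite speed of propagation, $w_j=w$ on $\mathcal C$. So no singularity forms on the axis, and $w_j$ exists on $[T_1,j]$ for any $T_1\ge3\xi_0$.

By the energy identity, the energy of $w_j$ in $r\ge t-\xi_0$ at time $t$ is at most $\mathcal F(t)+Cw(j,R_j)^2$. If $T_1$ is large, this is small. Since $w_j\to0$ as $r\to\infty$, it follows that $|w_j|\le1$ there, and that this energy is comparable to the squared $\cH$ norm.

These bounds give a subsequence converging locally uniformly to a weak solution, which equals $w$ on $\mathcal C$ and satisfies \eqref{exten}. It is regular near the axis. Away from the axis, weak solutions with locally bounded energy are unique, since the equation is one-dimensional with Lipschitz nonlinearity. So the limit is the finite energy solution determined by its data at time $T_1$, and this solution is global.
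\end{proof}

\section{Decomposition of the solution as in \eqref{dec}}\label{secdec}
Let $v$ be the free wave in \eqref{rad}, where now $m=1$. On $r\ge t/2$, \eqref{dec} follows from \eqref{rad} and $\|(\pi-Q,0)\|_{\cH(t/2,\infty)}\lesssim\lambda/t$. On $r\le t/2$, the norm of $(v,v_t)$ tends to zero, and \eqref{in1} gives
\begin{equation}\label{insmall}
\|(u-Q,u_t)\|_{\cH(0,t/2)}\lesssim\delta(t)+|\lambda'|L^{1/2},
\end{equation}
which tends to zero by Lemma \ref{lam}. This proves the first assertion of Theorem \ref{thmA}.

Under the hypotheses of the second assertion, $|\lambda'|\lesssim t^{\nu-1}$ by interpolation, and $L\lesssim\log t$. So the right side of \eqref{insmall} is $O(t^{\nu-1}\log t)$. Take $\theta=(1-\nu)/3$. Then $\eta^\theta Z_0\in L^2$ by \eqref{in2}. Proposition \ref{outer} and \eqref{flux} give $|w|\lesssim t^{-\theta}$ for $t/2\le r\le t-\xi_0$, and $\mathcal F(t)\lesssim t^{-2\theta}$. With \eqref{in1} and \eqref{exten}, we get
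\[
\sup_{r\ge t/4}|w|+\|w/r\|_{L^2(r\ge t/4,\,r\,dr)}\lesssim t^{-\theta}.
\]
Let $\chi=\chi(r/t)$ be a smooth cutoff, equal to $0$ for $r\le t/4$ and to $1$ for $r\ge t/2$. Then $z=\chi w$ solves \eqref{lin} with a source consisting of $\chi(\sin2w-2w)/(2r^2)$ and a commutator. The $L^2(r\,dr)$ norm of this source is
\[
\lesssim t^{-1-3\theta}+t^{-1}\|(w,w_t)\|_{\cH(t/4,t/2)}\lesssim t^{\nu-2}\log t .
\]
By Duhamel's formula from $t=\infty$, there is a free wave $v$ with $\|(z+v,z_t+v_t)\|_\cH\lesssim t^{\nu-1}\log t$. Finally,
\[
u-Q-v=(1-\chi)\ep+\chi(\pi-Q)-(z+v),\qquad u_t-v_t=(1-\chi)u_t+\chi_tw-(z_t+v_t).
\]
Each term is $O(t^{\nu-1}\log t)$ in the appropriate norm. This completes the proof of Theorem \ref{thmA}.

\section{Necessary conditions}\label{secnec}
In this section $u$ is any finite energy solution on a half-line, $m$ is as in \eqref{res}, and $w=m\pi-u$. Define
\[
d(T)^2=\frac1T\int_{T/4}^{4T}\|(w,w_t)(t)\|^2_{\cH(T/100,\,T/50)}\,dt .
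\]

\subsection{The self-similar region}
\begin{lemma}\label{self}
We have $\int^\infty d(T)^2\,dT/T<\infty$ and $d(T)\to0$.
\end{lemma}
\begin{proof}
Let $\sigma_0=399/401$, and consider the region $\eta_0\le\eta\le\eta_1$, $0\le\xi\le\sigma_0\eta$. There $r\gtrsim\eta$. By \eqref{rad}, $|w|\le1$ there if $\eta_0$ is large. Let $n(\sigma)$, $a(\sigma)$ and $b(\sigma)$ be the norms in $L^2((\eta_0,\eta_1),d\eta)$ of $\psi/\eta$, $\psi_\eta$ and $\sigma^{1/2}\psi_\xi$ on the ray $\xi=\sigma\eta$. The flux bounds show that $n(0)$, $a(0)$ and the $L^2(d\xi)$ norm of $\psi_\xi$ on $\eta=\eta_1$ are bounded independently of $\eta_1$.

Integrating $\psi_\xi$ and $\psi_{\xi\eta}$ in $\xi$ from $\xi=0$, and using \eqref{psi}, gives
\[
n(\sigma)\le C+\int_0^\sigma\tau^{-1/2}b(\tau)\,d\tau,\qquad a(\sigma)\le C+C\int_0^\sigma n(\tau)\,d\tau .
\]
Next integrate $\psi_{\xi\eta}$ in $\eta=\xi/\tau$ from $\eta=\eta_1$. We have $|d\eta|/\eta=d\tau/\tau$, and the $L^2(d\xi)$ norm of $\psi/\eta$ on the ray $\xi=\tau\eta$ is $\tau^{1/2}n(\tau)$. Hence
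\[
b(\sigma)\le C+C\int_0^\sigma\tau^{-1/2}n(\tau)\,d\tau .
\]
By Gronwall's inequality, $n$, $a$ and $b$ are bounded on $[0,\sigma_0]$, uniformly in $\eta_1$. Integrating in $\sigma$ and letting $\eta_1\to\infty$, we obtain for large $T_0$
\[
\int_{T_0}^\infty\|(w,w_t)(t)\|_{\cH(t/400,\,t/10)}^2\frac{dt}t<\infty .
\]
Both assertions follow.
\end{proof}

\subsection{The upper bound}
Let $q=w_r+r^{-1}\sin w$. Then
\begin{equation}\label{sys}
rw_{tt}=(rq)_r-q\cos w,\qquad q_t=w_{tr}+r^{-1}w_t\cos w .
\end{equation}
It follows that
\begin{equation}\label{mom}
\partial_r\big(r^2(w_t^2+q^2)\big)-2\partial_t(r^2w_tq)=2r\big((1-\cos w)w_t^2+q^2\cos w\big).
\end{equation}
For an interval $I=[t_1,t_2]$, let $I_r=[t_1-r,t_2+r]$ and
\[
Y_I(r)=r^2\int_{I_r}(w_t^2+q^2)(t,r)\,dt .
\]
When we differentiate $Y_I$ using \eqref{mom}, the endpoint terms are $r^2(w_t\pm q)^2\ge0$. So
\begin{equation}\label{mono}
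Y_I'(r)\ge2r\int_{I_r}q^2\cos w\,dt\ge-\frac2rY_I(r).
\end{equation}
Where $|w|<\pi$, we put $\mu=r\tan(w/2)$, which satisfies
\begin{equation}\label{mu}
\mu_t=\frac{rw_t}{1+\cos w},\qquad\mu_r=\frac{rq}{1+\cos w}.
\end{equation}

Now take $T$ large, rescale to $T=1$, and write $d=d(T)$ and $I=[\frac13,3]$. We can choose $r_0\in[\frac1{100},\frac1{50}]$ so that
\begin{equation}\label{r0}
\int_{1/4}^4(w_t^2+w_r^2+w^2)(t,r_0)\,dt\lesssim d^2 .
\end{equation}

\begin{lemma}\label{point}
For $t\in I$ and $r\le r_0$, we have $|w(t,r)|\lesssim d/r$.
\end{lemma}
\begin{proof}
Let $r_*$ be the infimum of those $\rho>0$ for which $|w|\le\pi/2$ on $\{\rho\le r\le r_0,\ t\in I_r\}$. By \eqref{rad}, $r_*<r_0$. On $(r_*,r_0]$, \eqref{mono} shows that $Y_I$ is nondecreasing, so $Y_I\lesssim d^2$. By \eqref{mu}, $\mu_t$ and $\mu_r$ are then $O(d)$ in $L^2(I_r)$.

Integrating $\mu_r$ from $r_0$ gives $\|\mu(\cdot,r)\|_{H^1(I_r)}\lesssim d$, and hence $|\mu|\lesssim d$. This proves the lemma for $r>r_*$, because $|w|\le2|\mu|/r$. If $r_*>0$, then $|w|=\pi/2$, and so $|\mu|=r_*$, at some point of $I_{r_*}\times\{r_*\}$. Thus $r_*\lesssim d$. Since $w$ is bounded, the lemma also holds for $r\le r_*$.
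\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
By \eqref{res}, $|w(T,\lambda_n(T))|\to\pi/2$. Lemma \ref{point} therefore gives
\begin{equation}\label{ld}
\lambda_n(T)\lesssim Td(T),
\end{equation}
and the theorem follows from Lemma \ref{self}.
\end{proof}

\subsection{The second derivative of the scale}
Assume now \eqref{dec} and \eqref{reg}. Then
\begin{equation}\label{unif}
\sup_r|w(t,r)-2\arctan(\lambda(t)/r)|\to0 .
\end{equation}
So $\lambda_*(t)=\mu(t,\lambda(t))$ is defined for large $t$, and $\lambda_*\sim\lambda$.

\begin{proposition}\label{second}
For every $\phi\in C_c^\infty((\frac12,2))$ and all large $T$,
\[
\Big|\frac1T\int\lambda_*(T\tau)\phi''(\tau)\,d\tau\Big|\le C_\phi\frac{d(T)}{\log(T/\lambda(T))}.
\]
\end{proposition}
\begin{proof}
Rescale as above. In this proof, $\ell=\lambda(T)/T$ and $L=\log(1/\ell)$ are constants, and $o(1)$ refers to $T\to\infty$. By \eqref{reg}, $\lambda\asymp\ell$ on $[\frac14,4]$. If $d\ge\ell L$, the estimate is trivial. By \eqref{ld}, we may therefore assume that
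\begin{equation}\label{range}
\ell\lesssim d\le\ell L .
\end{equation}
Fix a small constant $c$ and a large constant $K$, and set
\[
r_1=c\ell,\qquad\mu_1(t)=\mu(t,r_1),\qquad W=2\arctan(\mu_1/r),\qquad g=w-W .
\]
By \eqref{unif}, $\mu_1=(1+o(1))\lambda$ and $\sup|g|=o(1)$. Also $g=0$ at $r=0$ and at $r=r_1$, and
\begin{equation}\label{geq}
g_r+\frac\omega rg=q,\qquad\omega=\int_0^1\cos(W+xg)\,dx .
\end{equation}
We choose $c$ and $K$ so that $\cos w$ and $\omega$ are at most $-0.9$ for $r\le r_1$, and at least $\frac12$ for $r\ge K\ell$. Note that $1+\cos w\gtrsim1$ for $r\ge r_1$.

\smallskip\noindent\emph{Step 1: the region $r\ge r_1$.} By \eqref{mono}, for every interval $\tilde I\subset I$,
\begin{equation}\label{qm}
Y_{\tilde I}(r)\lesssim Y_{\tilde I}(r')\lesssim d^2\quad(r_1\le r\le r'\le r_0),\qquad\int_{K\ell}^{r_0}\!\!\int_Irq^2\,dt\,dr\lesssim d^2 .
\end{equation}
Solving \eqref{geq} from $r_1$ gives $|g(t,r)|\lesssim\int_{r_1}^r(\rho/r)^{1/2}|q(t,\rho)|\,d\rho$. Hence
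\begin{equation}\label{gY}
\|g(\cdot,r)\|_{L^2(\tilde I)}\lesssim Y_{\tilde I}(r)^{1/2},\qquad r_1\le r\le r_0 .
\end{equation}

\smallskip\noindent\emph{Step 2: gaining a logarithm.} We use the virial identity
\[
\partial_t(r^2w_tw_r)=\tfrac12\partial_r\big(r^2(w_t^2+w_r^2)-\sin^2w\big)-rw_t^2 .
\]
Multiply it by the square of a cutoff supported in $I$ and equal to $1$ on $I'=[\frac25,\frac52]$, and integrate over $r\le r_0$. By \eqref{r0} and Cauchy--Schwarz,
\[
\int_{I'}\!\int_0^{r_0}rw_t^2\,dr\,dt\lesssim d^2+\int_I\!\int_0^{r_0}r^3w_r^2\,dr\,dt\lesssim d^2+\ell^2L .
\]
In the last step, the region $r\le r_1$ contributes $O(r_1^2E)$. For $r\ge r_1$ we used $r|w_r|\le r|q|+|g|+C\ell/r$, together with \eqref{qm} and \eqref{gY}.

Let $I''=[\frac49,\frac94]$ and $Y=Y_{I''}$. Combining the last bound with \eqref{qm} gives
\[
\int_{\ell^{1/2}}^{\ell^{1/4}}Y(r)\frac{dr}r\lesssim d^2+\ell^2L .
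\]
This range of $r$ has logarithmic length $L/4$. So \eqref{qm}, \eqref{range} and \eqref{mu} yield
\begin{equation}\label{gain}
Y(r)\lesssim\frac{d^2}L+\ell^2\lesssim\ell d\quad(r_1\le r\le\ell^{1/2}),\qquad\|\mu_1'\|_{L^2(I'')}^2\lesssim\ell d .
\end{equation}

\smallskip\noindent\emph{Step 3: the region $r\le r_1$.} Let $\chi(t)$ be a cutoff supported in $I''$ and equal to $1$ on $[\frac12,2]$. Put
\[
X_1=\iint_{r\le r_1}\chi^2rw_t^2\,dr\,dt,\qquad X_2=\iint_{r\le r_1}\chi^2rq^2\,dr\,dt .
\]
Multiplying \eqref{geq} by $g$, integrating, and using $\omega\le-0.9$, we get at each time
\begin{equation}\label{hardy}
\int_0^{r_1}\frac{g^2}r\,dr\lesssim\int_0^{r_1}rq^2\,dr\lesssim E .
\end{equation}
Integrate \eqref{mom} against $\chi^2$ over $r\le r_1$. The boundary term is at most $Y(r_1)$, and the term containing $\chi'$ is $O(\ell X_1^{1/2})$. Thus
\[
1.9\,X_1-X_2\le C\ell d+C\ell X_1^{1/2}.
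\]
Next, multiplying the first equation of \eqref{sys} by $\chi^2g$ and using \eqref{geq} gives
\[
\iint_{r\le r_1}\chi^2q\big(rq+(\cos w-\omega)g\big)=\iint_{r\le r_1}rw_t\big(\chi^2w_t-\chi^2W_t+2\chi\chi'g\big).
\]
Here $|\cos w-\omega|\le|g|=o(1)$ and $\int_0^{r_1}rW_t^2\,dr\lesssim\mu_1'^2$. By \eqref{gain} and \eqref{hardy},
\[
(1-o(1))X_2\le X_1+C\big((\ell d)^{1/2}+\ell\big)X_1^{1/2}.
\]
Since $\ell^2\lesssim\ell d$, these two inequalities and \eqref{hardy} imply
\begin{equation}\label{core}
\int_{1/2}^2\int_0^{r_1}\Big(w_t^2+q^2+\frac{g^2}{r^2}\Big)r\,dr\,dt\lesssim\ell d .
\end{equation}

\smallskip\noindent\emph{Step 4: testing against the resonance.} Let $\zeta=2r/(r^2+\mu_1^2)$, so that $r\zeta_r=-\zeta\cos W$. Multiply the first equation of \eqref{sys} by $\phi\zeta$ and integrate over $r\le r_0$:
\begin{equation}\label{test}
\iint\phi'r\zeta w_t=-\int\phi\,r\zeta q\big|_{r=r_0}dt+\iint\phi\,q\zeta(\cos w-\cos W)-\iint\phi\,r\zeta_tw_t .
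\end{equation}
The boundary term is $O(d)$ by \eqref{r0}. For $r\le r_1$ we have $\zeta\lesssim\ell^{-1}$ and $|\zeta_t|\lesssim\ell^{-2}|\mu_1'|$. By \eqref{gain} and \eqref{core}, this region contributes $O(d)$ to each of the three double integrals.

For $r\ge r_1$ we have $\zeta\lesssim r^{-1}$, $|\zeta_t|\lesssim\ell r^{-3}|\mu_1'|$ and $|r\zeta-2|\lesssim\ell^2r^{-2}$. We use \eqref{gY}, together with \eqref{gain} for $r\le\ell^{1/2}$ and \eqref{qm} for larger $r$. On the support of $\phi$ this gives
\begin{align*}
\iint_{r\ge r_1}|q\zeta g|&\lesssim\int_{r_1}^{r_0}\frac{Y}{r^2}\,dr\lesssim d+d^2\ell^{-1/2}\lesssim d,\\
\iint_{r\ge r_1}r|\zeta_tw_t|&\lesssim(\ell d)^{1/2}\ell\int_{r_1}^{r_0}\frac{Y^{1/2}}{r^3}\,dr\lesssim d+(\ell d)^{1/2}d\lesssim d,\\
\iint_{r\ge r_1}|r\zeta-2||w_t|&\lesssim\ell^2\int_{r_1}^{r_0}\frac{Y^{1/2}}{r^3}\,dr\lesssim d .
\end{align*}
So \eqref{test} reduces, after an integration by parts in $t$, to
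\[
\int\phi''(t)\int_{r_1}^{r_0}(W+g)\,dr\,dt=O(d).
\]
The contribution of $g$ is $O(d)$ by \eqref{gY}, and $\int_{r_1}^{r_0}W\,dr=2\mu_1L+O(\ell)$. Therefore $|\int\phi''\mu_1|\lesssim d/L$.

Finally, $r_1\le\lambda(t)\le K\ell$. So \eqref{mu} and \eqref{qm} give $\|\lambda_*-\mu_1\|_{L^2(I)}\lesssim\ell d\lesssim d/L$, which completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}
Let $\lambda=o(t)$ satisfy \eqref{reg}, and let $f\sim\lambda$ be continuous. For $j\ge3$, choose a smooth $\phi_j\ge0$ with integral $1$, supported in $|\tau-1|\le1/j$. Set
\[
f_j(t)=\int f(t\tau)\phi_j(\tau)\,d\tau .
\]
Then $f_j$ is smooth, $f_j\asymp\lambda$, and $|f_j^{(k)}|\le C_{j,k}\lambda/t^k$ for large $t$. By \eqref{reg}, $\limsup_{t\to\infty}|f_j/\lambda-1|\to0$ as $j\to\infty$.

\begin{lemma}\label{glue}
If every $f_j$ belongs to $\Lambda_2$, then $\lambda\sim\tilde\lambda$ for some $\tilde\lambda\in\Lambda_2$. This applies in particular if $\int^\infty\lambda^2L^2t^{-3}dt<\infty$.
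\end{lemma}
\begin{proof}
Let $\tilde\lambda=f_j$ on $[2T_j,T_{j+1}]$, and pass from $f_{j-1}$ to $f_j$ on $[T_j,2T_j]$ with a cutoff in $t/T_j$. The transition contributes at most $C_j(\lambda L/t)^2|_{t=T_j}$ to \eqref{L2}, and this tends to zero as $T_j\to\infty$. Choose $T_j$ inductively so large that this contribution, and the tail of \eqref{L2} for $f_j$ beyond $T_j$, are at most $2^{-j}$. If the $T_j$ grow fast enough, then also $\tilde\lambda\sim\lambda$. The last assertion follows from $|f_j''|\le C_j\lambda/t^2$.
\end{proof}

The sufficiency in Theorem \ref{thmC} follows from Theorem \ref{thmA}. For the necessity, take $f=\lambda_*$. A change of variables and Proposition \ref{second} give
\[
t|f_j''(t)|=\Big|\frac1t\int\lambda_*(t\tau)(\tau^2\phi_j)''\,d\tau\Big|\le C_j\frac{d(t)}{L(t)} .
\]
By Lemma \ref{self} and Theorem \ref{thmB}, each $f_j$ satisfies \eqref{L2}. Lemma \ref{glue} completes the proof.

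\section{Finite time blow-up}
We prove Theorem \ref{thmD}. For the construction, the solution of \eqref{eps} is now defined on $\{\xi>0,\ \eta\le\eta_1\}$ for small $\eta_1$. Lemma \ref{lam} and Proposition \ref{inner} are scale invariant, so they apply for small $T$. Thus $Z_0\in L^2(0,\eta_1)$, and $\xi_0^{-1/2}|\psi_0|\to0$ as $\xi_0\to0$.

Letting $\xi_0\to0$ in Proposition \ref{outer} with $\theta=0$ gives $Z\in L^2(0,\eta_1)$, where the supremum defining $Z$ is now over $0<\xi\le\eta/3$. By \eqref{psi},
\[
|\psi_\xi(\xi,\eta)|\le G(\xi):=Z_0(3\xi)+C\int_{3\xi}^{\eta_1}Z(y)\frac{dy}y,
\]
and $G\in L^2$ by Hardy's inequality. Hence
\[
\|(w,w_t)(t)\|_{\cH(t/2,t)}^2\lesssim\int_0^{t/2}G^2+\int_0^{2t}Z^2\to0 .
\]
With \eqref{insmall}, this gives $\|(u-Q,u_t)\|_{\cH(0,t)}\to0$. At a small time $t_1$, extend the data from $r<t_1$ to finite energy data and solve backward. The resulting solution equals $u$ on $r<t$, so it exists on $(0,t_1]$ and has the required behavior.

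For the necessary conditions we use the finite time case of \cite[Theorem 1]{JL}. It gives an integer $m$, signs $\iota_j$, and scales $\lambda_1\ll\dots\ll\lambda_n\ll t$ such that \eqref{res} holds as $t\to0^+$, with $v=0$ and with $\cH(0,t)$ in place of $\cH$. In particular, $w=m\pi-u$ tends to zero uniformly on $\alpha t\le r\le t$, for every $\alpha>0$.

In the proof of Lemma \ref{self}, we fix a small $\eta_1$ and let $\eta_0\to0$. This gives $\int_0d(T)^2\,dT/T<\infty$ and $d(T)\to0$. Lemma \ref{point} and Proposition \ref{second} are scale invariant and involve only the region $r\le t/10$, so they hold for small $T$. Lemma \ref{glue} holds with $T_j\to0$. This completes the proof.

\begin{thebibliography}{99}
\bibitem{CTZ} D. Christodoulou and A. S. Tahvildar-Zadeh, \emph{On the asymptotic behavior of spherically symmetric wave maps}, Duke Math. J. 71 (1993).
\bibitem{Co} E. T. Copson, \emph{On the Riemann--Green function}, Arch. Rational Mech. Anal. 1 (1958), 324--348.
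\bibitem{CKLS} R. C\^ote, C. Kenig, A. Lawrie and W. Schlag, \emph{Characterization of large energy solutions of the equivariant wave map problem: II}, Amer. J. Math. 137 (2015).
\bibitem{CKS} R. C\^ote, C. Kenig and W. Schlag, \emph{Energy partition for the linear radial wave equation}, Math. Ann. 358 (2014).
\bibitem{DK} R. Donninger and J. Krieger, \emph{Nonscattering solutions and blowup at infinity for the critical wave equation}, Math. Ann. 357 (2013).
\bibitem{DKMM} T. Duyckaerts, C. Kenig, Y. Martel and F. Merle, \emph{Soliton resolution for critical co-rotational wave maps and radial cubic wave equation}, Comm. Math. Phys. 391 (2022).
\bibitem{GK} C. Gao and J. Krieger, \emph{Optimal polynomial blow up range for critical wave maps}, Commun. Pure Appl. Anal. 14 (2015).
\bibitem{H} G. H. Hardy, \emph{Orders of Infinity}, Cambridge University Press, 1910.
\bibitem{HK} S. Hwang and K. Kim, \emph{Construction of infinite time bubble tower solutions to critical wave maps equation}, arXiv:2603.01793.
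\bibitem{J} J. Jendrej, \emph{Construction of two-bubble solutions for energy-critical wave equations}, Amer. J. Math. 141 (2019).
\bibitem{JK} J. Jendrej and J. Krieger, \emph{Concentric bubbles concentrating in finite time for the energy critical wave maps equation}, arXiv:2501.08396.
\bibitem{JL} J. Jendrej and A. Lawrie, \emph{Soliton resolution for energy-critical wave maps in the equivariant case}, J. Amer. Math. Soc. 38 (2025); arXiv:2106.10738.
\bibitem{JLR} J. Jendrej, A. Lawrie and C. Rodriguez, \emph{Dynamics of bubbling wave maps with prescribed radiation}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\bibitem{JYZ} J. Jendrej, Y. Yin and L. Zhao, \emph{Nonexistence of blow-up solutions with smooth radiation for energy-critical equivariant wave maps}, arXiv:2607.04952.
\bibitem{Je} U. Jeong, \emph{Quantized slow blow-up dynamics for the energy-critical corotational wave map problem}, Anal. PDE 18 (2025).
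\bibitem{KP} J. Krieger and J. M. Palacios, \emph{Long finite time bubble trees for two co-rotational wave maps}, arXiv:2602.22825.
\bibitem{KST} J. Krieger, W. Schlag and D. Tataru, \emph{Renormalization and blow up for charge one equivariant critical wave maps}, Invent. Math. 171 (2008).
\bibitem{P1} M. Pillai, \emph{Infinite time blow-up solutions to the energy critical wave maps equation}, Mem. Amer. Math. Soc. 284 (2023); arXiv:1905.00167.
\bibitem{P2} M. Pillai, \emph{Global, non-scattering solutions to the energy critical wave maps equation}, Comm. Math. Phys. 399 (2023).
\bibitem{RR} P. Rapha\"el and I. Rodnianski, \emph{Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang--Mills problems}, Publ. Math. IH\'ES 115 (2012).
\bibitem{RS} I. Rodnianski and J. Sterbenz, \emph{On the formation of singularities in the critical $O(3)$ $\sigma$-model}, Ann. of Math. 172 (2010).
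\bibitem{STZ1} J. Shatah and A. S. Tahvildar-Zadeh, \emph{Regularity of harmonic maps from the Minkowski space into rotationally symmetric manifolds}, Comm. Pure Appl. Math. 45 (1992).
\bibitem{STZ2} J. Shatah and A. S. Tahvildar-Zadeh, \emph{On the Cauchy problem for equivariant wave maps}, Comm. Pure Appl. Math. 47 (1994).
\bibitem{Z} E. Zuazua, \emph{Exact controllability for semilinear wave equations in one space dimension}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 10 (1993).
\end{thebibliography}
\end{document}
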